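\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Main}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathbb V}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}

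\begin{document}

\title{Nonuniform measure rigidity in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be an ergodic hyperbolic measure for a $C^{1+\theta}$ action of
$\Z^k$ or $\R^k$, $k\ge2$, on a compact manifold of any dimension, and assume
that no proper subsum of its Lyapunov exponents vanishes. If no two exponents
are negatively proportional, positive entropy of one element forces $\mu$ to be
absolutely continuous. When negatively proportional exponents are allowed we
give a necessary and sufficient entropy condition. Both results come from an
integrality theorem for the Ledrappier--Young coefficients which makes no
assumption on the exponents. For $C^\infty$ actions without negatively
proportional exponents we also show that stable conditional measures are
equivalent to volume on smooth submanifolds.
\end{abstract}

\maketitle

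\section{Introduction}

Kalinin, Katok and Rodriguez Hertz \cite{KKRH} proved that an ergodic measure
of positive entropy for a $C^{1+\theta}$ action of $\Z^k$, $k\ge2$, on a
$(k+1)$-manifold is absolutely continuous if its Lyapunov exponents are in
general position. They proved the same for locally free $\R^k$ actions in
dimension $2k+1$. This paper removes the link between rank and dimension and
allows multiple and proportional exponents.

Throughout, $\alpha$ is a $C^{1+\theta}$ action, $\theta>0$, of $\Z^k$ or
$\R^k$, $k\ge2$, on a compact manifold $M$, and $\mu$ is an ergodic invariant
probability measure. Let $\chi_1,\dots,\chi_l$ be the distinct nonzero Lyapunov
exponents, viewed as linear functionals on $\R^k$, with multiplicities
$m_1,\dots,m_l$. Their kernels are the \emph{Lyapunov hyperplanes}, and elements
outside these hyperplanes are \emph{regular}. For a $\Z^k$ action, $\mu$ is
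\emph{hyperbolic} if there is no zero exponent. For an $\R^k$ action this means
that the action is locally free and the zero exponent has multiplicity $k$.
By \cite{LY,BRW} there are numbers $\gamma_i\in[0,m_i]$, the
\emph{Ledrappier--Young coefficients}, which measure the dimension of $\mu$ in
the direction of $\chi_i$ and satisfy
\begin{equation}\label{LYF}
h_\mu(\alpha(\mathbf t))=\sum_{\chi_i(\mathbf t)>0}\gamma_i\chi_i(\mathbf t),
\qquad \sum_{i=1}^l\gamma_i\chi_i=0 .
\end{equation}

\begin{definition}
The spectrum of $\mu$ is \emph{indecomposable} if $\sum n_i\chi_i\ne0$ for all
integers $0\le n_i\le m_i$ with $0<\sum n_i<\sum m_i$. It is \emph{totally
non-symplectic} (TNS) if no $\chi_i$ is a negative multiple of another. The
entropy is \emph{balanced} at a Lyapunov hyperplane $L$ if
$\sum_{\ker\chi_i=L}\gamma_i\chi_i=0$.
\end{definition}

\begin{Main}
Let $\mu$ be hyperbolic with indecomposable spectrum.
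\begin{enumerate}
\item If the spectrum is TNS and some element has positive entropy, then $\mu$
is absolutely continuous.
\item Without the TNS assumption, suppose that there are at least two Lyapunov
hyperplanes. Then $\mu$ is absolutely continuous if and only if the entropy
fails to be balanced at one of them.
\end{enumerate}
\end{Main}

Any $k$ of $k+1$ exponents in general position are linearly independent. Such a
spectrum is therefore indecomposable and TNS, and (1) contains the Main Theorem
of \cite{KKRH}. A simple new case is a $\Z^2$ action on a $4$-manifold with
independent exponents $\chi_1,\chi_2$ and the double exponent
$-(\chi_1+\chi_2)/2$. Neither spectral assumption can be dropped from (1). In
particular, the last two conjectures of the March 2008 version of \cite{KKRH},
which omit indecomposability, fail as stated for an elementary reason
(Section~\ref{examples}). The next theorem describes what survives for a
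decomposable spectrum. It allows zero exponents.

\begin{theorem}\label{structure}
Suppose that the spectrum of $\mu$ is TNS.
\begin{enumerate}
\item All the coefficients $\gamma_i$ are integers.
\item If $\alpha$ is $C^\infty$, then the conditional measures of $\mu$ on each
coarse Lyapunov foliation $W^c$ are equivalent to volume on connected smooth
submanifolds $S_c(x)\subset W^c(x)$. The conditional measures on the stable
foliation of any regular element are equivalent to volume on connected smooth
submanifolds $Z(x)$. Here $Z(x)$ contains $S_c(x)$ for each contracted class
$c$, and $T_xZ(x)$ is the direct sum of the corresponding spaces $T_xS_c(x)$.
\end{enumerate}
\end{theorem}

By (1) and \cite{BPS}, every hyperbolic TNS measure of a $\Z^k$ action has
integer Hausdorff dimension.

The closest earlier work is by Katok and Rodriguez Hertz \cite{KRH}. They treat
hyperbolic measures whose exponents are simple and pairwise non-proportional,
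and prove absolute continuity when the entropy function is non-differentiable
at every Lyapunov hyperplane. For that class of measures, the first parts of the
two theorems above already follow from \cite[Theorem 4.1]{KKRH} and the entropy
formula of Brown, Rodriguez Hertz and Wang \cite{BRW}. The statement on stable
foliations in Theorem~\ref{structure}(2) was conjectured for the same class in
\cite[Section 2.1]{KRH}, with $C^{1+\theta}$ regularity. We prove it for
$C^\infty$ actions and all TNS spectra. The paper \cite{KRH} also indicates that
normal forms should extend its approach to certain TNS cases. For algebraic
actions the corresponding results are due to Katok and Spatzier \cite{KSp} and
to Einsiedler and Lindenstrauss \cite{EL}. The symmetry of entropy theorem in
\cite{EL} is the model for our technical Theorem~\ref{tech}.

The main obstacle is that an element of a Lyapunov hyperplane need not have
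bounded derivatives along the corresponding foliation. In \cite{KKRH} a time
change corrects this on a line bundle, but one time parameter cannot correct a
matrix cocycle. We leave the cocycle unbounded and use only that its $n$-th
iterate carries $o(n)$ information. This suffices for a version of the
$\pi$-partition argument of \cite{KSp} (Theorem~\ref{symmetry}). That theorem
resembles the invariance principle \cite{L86,AV}, but it applies to sections
with values in an arbitrary Borel $G$-space.

\section{Preliminaries}

\subsection{Lyapunov exponents and suspension}

Suspension preserves the nonzero exponents, the coefficients $\gamma_i$, the
stable conditional measures and absolute continuity. We therefore consider only
$\R^k$ actions. We write $\chi_i(f)=\chi_i(\mathbf t)$ for
$f=\alpha(\mathbf t)$. Ergodic elements are dense in $\R^k$ \cite{PS}.

Let $TM=E_0\oplus\dots\oplus E_l$ be the Oseledets splitting, with $\chi_0=0$.
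For almost every $x$ we have $\|D_xf^nv\|=e^{n\chi_i(f)+o(n)}\|v\|$ uniformly in
$v\in E_i(x)$, and the projections $\pr_i$ onto $E_i(f^nx)$ have norm
$e^{o(n)}$. A \emph{coarse class} $c$ is a maximal set of indices of positively
proportional nonzero exponents, and $E_c=\bigoplus_{i\in c}E_i$.

Each argument below involves only a countable group $\Lambda$ of elements of the
action, and we discard $\Lambda$-invariant null sets freely. A property holds
\emph{along} an equivalence relation if it holds for all related pairs in a set
of full measure. Relations which agree on a set of full measure are identified.
A foliation is identified with the relation of lying in one leaf.

\subsection{Invariant manifolds and entropy}

We use the following known facts. Those from \cite{BRW} are stated there for
$\Z^d$, and we apply them to finitely generated subgroups of $\R^k$.

\smallskip
(P1) \cite[Section 4]{BRW} For $\lambda<0$ the sets
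$\{y:\limsup\frac1n\log d(f^nx,f^ny)\le\lambda\}$ form a \emph{strong stable
foliation} of $f$, tangent to $\bigoplus_{\chi_i(f)\le\lambda}E_i$. The largest
one is $W^s_f$, and $W^u_f=W^s_{f^{-1}}$. These foliations are
$\alpha$-invariant, and inclusion of their tangent distributions implies
inclusion of leaves, also for different elements. Each $E_c$ is tangent to an
invariant \emph{coarse Lyapunov foliation} $W^c$, whose leaves are exponentially
contracted by every element with negative exponents on $E_c$.

\smallskip
(P2) \cite{LS,LY,BRW} Let $\cF$ be a strong stable foliation of $f$, or a coarse
foliation contracted by $f$. There is a measurable partition $\xi$ whose atoms
$\xi(x)$ are bounded neighborhoods of $x$ in $\cF(x)$, such that $f\xi$ refines
$\xi$, the partitions $f^n\xi$ increase to the partition into points, and
$\bigcup_n(f^{-n}\xi)(x)=\cF(x)$. The number $h(f,\cF)=H(f\xi\mid\xi)$ does not
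depend on $\xi$, and $h(f,W^s_f)=h_\mu(f)$. Ergodicity of $f$ is not required.

\smallskip
(P3) \cite[Part II and Theorem 13.1]{BRW} For such $\cF$,
$h(f,\cF)=\sum_{E_i\subset T\cF}\gamma_i|\chi_i(f)|$, where the $\gamma_i$ depend
neither on $f$ nor on $\cF$.

\smallskip
(P4) \cite{L84,LY}, \cite[Part II]{BRW} Let $f$ be $C^\infty$ and ergodic. Let
$S$ be an $f$-invariant measurable foliation with connected smooth leaves inside
the stable leaves. Then $h(f,S)$, defined as in (P2), is at most the absolute
value of the sum of the exponents of $f$ on $TS$. Equality holds if and only if
the conditional measures on $S$ are absolutely continuous, and then they are
equivalent to volume.

\smallskip
The tameness assumed in \cite{BRW} is automatic in (P4). Indeed, let $r(x)$ be
the largest radius, below a small fixed constant, on which $S(x)$ is a graph over
$T_xS$ in exponential coordinates with second derivatives at most $1/r(x)$. Then
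$\log r\circ f-\log r$ is bounded, so $\log r(f^nx)=o(|n|)$ almost everywhere.

\subsection{Subrelations of the stable foliation}

We write $\mu^\zeta_x$ for conditional measures and
$I(\eta\mid\zeta)(x)=-\log\mu_x^\zeta(\eta(x))$. Let $\xi$ be the partition of
(P2) for $W^s_f$. For an $f$-invariant equivalence relation $\cR\subset W^s_f$,
let $\xi_\cR$ be the partition into intersections of atoms of $\xi$ with classes
of $\cR$. Call $\cR$ \emph{admissible} if $\xi_\cR$ is measurable, and put
$h(f,\cR)=H(f\xi\mid\xi_\cR)$. Strong stable foliations are admissible, and for
them this agrees with (P2). For $n\ge0$ we have
$f^n\xi_\cR=f^n\xi\vee\xi_\cR$, and so
\begin{equation}\label{additive}
I(f^n\xi\mid\xi_\cR)=\sum_{j=0}^{n-1}I(f\xi\mid\xi_\cR)\circ f^{-j}.
\end{equation}

\begin{lemma}\label{countable}
Let $T$ be an automorphism of a Lebesgue probability space. Let $\eta$ be a
measurable partition with $T\eta\ge\eta$ and $H(T\eta\mid\eta)<\infty$. If
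$\zeta\ge\eta$ is measurable and $\cC$ is any countable partition, then
$H(T^n\eta\mid\zeta)-H(T^n\eta\mid\zeta\vee\cC)=o(n)$.
\end{lemma}

\begin{proof}
Let $\cC'$ be a finite partition obtained by merging all but finitely many atoms
of $\cC$ into one set $B$. Adding $\cC'$ to $\zeta$ lowers the entropy by at most
$H(\cC')$. Replacing $\cC'$ by $\cC$ changes the information function only on
$B$. By the Gibbs inequality on the atoms of $\zeta\vee\cC'$,
\[
\int_BI(T^n\eta\mid\zeta\vee\cC')\le\int_BI(T^n\eta\mid\eta)
=\sum_{j=0}^{n-1}\int_{T^{-j}B}I(T\eta\mid\eta).
\]
This is at most $\e n$ when $B$ has small enough measure.
\end{proof}

The next lemma is a standard equality case; compare \cite{LX}.

\begin{lemma}\label{equality}
If $\cR'\subset\cR$ are admissible and $h(f,\cR')=h(f,\cR)$, then $\cR'=\cR$.
This applies whenever $\mu_x^{\xi_\cR}(\xi_{\cR'}(x))>0$ almost everywhere.
\end{lemma}

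\begin{proof}
By \eqref{additive}, $H(f^n\xi\mid\xi_{\cR'})=H(f^n\xi\mid\xi_\cR)<\infty$. Hence
the conditional measures for $\xi_{\cR'}$ and $\xi_\cR$ agree on $f^n\xi$ for
every $n$, so $\xi_{\cR'}=\xi_\cR$. Applying $f^{-n}$ gives $\cR'=\cR$. Under the
last assumption $\xi_{\cR'}=\xi_\cR\vee\cC$ with $\cC$ countable, and the
entropies agree by Lemma~\ref{countable}.
\end{proof}

\section{Proof of Main Theorem}

We deduce the Main Theorem from Theorem~\ref{tech} below.

\subsection{Absolute continuity}

Apply Theorem~\ref{tech} to every Lyapunov hyperplane $L$. It gives integers
$0\le n_i\le m_i$ with
\[
\sum_{\ker\chi_i=L}n_i\chi_i=\sum_{\ker\chi_i=L}\gamma_i\chi_i .
\]
Summing over $L$ and using \eqref{LYF}, we get $\sum n_i\chi_i=0$. Suppose that
the entropy is not balanced at some $L$. Then some $n_i$ is positive, and
indecomposability gives $n_i=m_i$ for all $i$. Since $\gamma_i\le m_i$, the
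inequality in \eqref{techeq} forces $\gamma_i=m_i$ for all $i$.

Thus a regular element and its inverse both satisfy Pesin's entropy formula. The
zero exponent corresponds to the orbit foliation, on which the conditional
measures are Haar. These two properties imply that $\mu$ is absolutely continuous
\cite[Theorem 3.1]{KKRH}; this is the version for flows of a theorem of
Ledrappier \cite{L84}.

In (1), positive entropy gives $\gamma_i>0$ for some $i$. By the TNS assumption
the entropy is not balanced at $\ker\chi_i$, which proves (1).

It remains to prove necessity in (2). If $\mu$ is absolutely continuous, Pesin's
formula gives $\gamma_i=m_i$ for all $i$. As there are at least two hyperplanes,
$\sum_{\ker\chi_i=L}m_i\chi_i$ is a proper subsum and so is nonzero. \qed

\subsection{The spectral assumptions are needed}\label{examples}

Let $\phi_t$ be a flow on the circle with a hyperbolic fixed point $p$. The
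following products are of the kind used in \cite[Section 8]{KKRH}.

Let $\alpha_0$ be a linear Cartan action of $\Z^2$ on $\T^3$, and let $\chi\ne0$
be a functional proportional to none of its exponents. The action
$\alpha_0(\mathbf n)\times\phi_{\chi(\mathbf n)}$ preserves the singular measure
$\mathrm{Haar}\times\delta_p$. Its exponents are simple and pairwise
non-proportional, and every nonzero element has positive entropy. So
indecomposability cannot be omitted.

Next take an Anosov diffeomorphism $F$ of $\T^2$ with a fixed point of Jacobian
different from $\pm1$. Let $\nu$ be an ergodic measure of positive entropy close
to the Dirac mass at that point. Its two exponents have nonzero sum. The singular
measure $\nu\times\delta_p$ for the action $F^m\times\phi_n$ is then hyperbolic
with indecomposable spectrum. So the TNS assumption cannot be omitted from (1).

\section{The technical theorem}\label{sectech}

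Nothing is assumed about the exponents in the following theorem. Its last
sentence gives Theorem~\ref{structure}(1).

\begin{theorem}\label{tech}
Let $L$ be a Lyapunov hyperplane and let $J^-,J^+$ be the two coarse classes with
kernel $L$, one of which may be empty. There are integers $0\le n_i\le m_i$,
$i\in J^-\cup J^+$, such that
\begin{equation}\label{techeq}
\sum_{i\in J^-}(\gamma_i-n_i)|\chi_i|=\sum_{i\in J^+}(\gamma_i-n_i)|\chi_i|\ \ge0 .
\end{equation}
If $\gamma_j=0$ for all $j$ in one of the two classes, then one can take
$n_i=\gamma_i$ for all $i\in J^-\cup J^+$.
\end{theorem}

\subsection{Outline of the proof}

Choose an element $g$ which lies in $L$ and in no other Lyapunov hyperplane, and
put $V^-=W^s_g$, $V^+=W^u_g$. Choose an ergodic element $f$ close to $g$ such
that the numbers $\lambda_i=\chi_i(f)$, $0\le i\le l$, are distinct, negative for
$i\in J^-$ and positive for $i\in J^+$. If $f$ is close enough to $g$, the other
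nonzero exponents have the same signs at $f$ and $g$, and are larger in modulus
at $f$ than those in $J^\pm$. By (P1), $V^-$ and $V^+$ are then strong stable
foliations of $f$ and $f^{-1}$ respectively. Let $\Lambda$ contain $f$ and $g$.

In Section~\ref{secsym} we construct subrelations of $W^s_f$ and $W^u_f$ of equal
entropy, such that holonomy invariance along $V^\pm$ implies holonomy invariance
along these subrelations. In Section~\ref{secflat} we turn such an invariance
property into a lower bound for entropy. In Section~\ref{secconcl} we apply this
bound to the affine structure on each quotient of successive strong stable
manifolds, and prove a matching upper bound.

\section{Symmetry of entropy for cocycles}\label{secsym}

\subsection{Entropy relative to a factor}

For an automorphism $R$ and a partition $\cP$ put
$\cP^m=\bigvee_{j=0}^{m-1}R^j\cP$ and $\cP_R=\bigvee_{j\in\Z}R^j\cP$.

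\begin{lemma}\label{relative}
Let $R\eta\ge\eta$ and $H(R\eta\mid\eta)<\infty$.
\begin{enumerate}
\item If $H(\cP)<\infty$, then
$H(R\eta\mid\eta\vee\cP_R)\ge H(R\eta\mid\eta)-H(\cP)$.
\item If $H(R\eta\mid\eta)=h(R)$, then
$H(R\eta\mid\eta\vee\mathcal A)=h(R)-h(R|_{\mathcal A})$ for every invariant
$\sigma$-algebra $\mathcal A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Number the atoms of $R\eta$ inside each atom of $\eta$ by decreasing conditional
measure. The logarithm of this number is at most $I(R\eta\mid\eta)$, so it is
integrable. Hence the numbering defines a partition $\cQ$ of finite entropy, and
$R^m\eta=\eta\vee\cQ^m$. By the chain rule and martingale convergence,
\begin{equation}\label{chain}
\frac1mH(R^m\eta\mid\eta\vee\cP^m)
=\frac1m\sum_{j=0}^{m-1}H(\cQ\mid\eta\vee R^{-j}\cP^m)
\longrightarrow H(R\eta\mid\eta\vee\cP_R).
\end{equation}
The left side is at least $H(R\eta\mid\eta)-H(\cP)$, which gives (1). In (2),
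\[
mh(R)\le H(\cP^m\vee\cQ^m\mid\eta)\le H(\cP^m\vee\cQ^m)\le mh(R)+o(m).
\]
So $\cP^m\vee\cQ^m$, and hence $\cP^m$, has mutual information $o(m)$ with
$\eta$. Therefore
\[
H(R^m\eta\mid\eta\vee\cP^m)=H(\cP^m\vee\cQ^m\mid\eta)-H(\cP^m\mid\eta)
=m\bigl(h(R)-h(R,\cP)\bigr)+o(m).
\]
Use \eqref{chain} and let finite partitions $\cP$ increase to $\mathcal A$.
\end{proof}

\subsection{Parallel fields}

A \emph{block cocycle} is a finite direct sum of measurable Euclidean vector
bundles on each of which $\Lambda$ acts linearly. We require each element to act
with bounded norm and to have a single, almost everywhere constant, Lyapunov
exponent on each summand. In orthonormal frames this is a cocycle $A(a,x)$ with
values in $G=\prod_jGL(d_j,\R)$. A \emph{holonomy} along a $\Lambda$-invariant
relation $\cR$ is a measurable family $\Theta_{xy}\in G$, $(x,y)\in\cR$, with
\[
\Theta_{yz}\Theta_{xy}=\Theta_{xz},\qquad
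\Theta_{ax,ay}A(a,x)=A(a,y)\Theta_{xy}\quad(a\in\Lambda).
\]
A \emph{field} is a measurable map $\omega$ from $M$ to a standard Borel
$G$-space $Y$. Put
\[
\cR[\omega]=\{(x,y)\in\cR:\ \omega(y)=\Theta_{xy}\omega(x)\},
\]
and call $\omega$ \emph{parallel} along $\cR$ if $\cR[\omega]=\cR$. Call $\omega$
\emph{equivariant} if $\omega(ax)=A(a,x)S_a\omega(x)$ for all $a\in\Lambda$, where
the $S_a$ are Borel automorphisms of $Y$ commuting with $G$. Every field $\omega$
generates the equivariant field
\[
\bar\omega(x)=\bigl(A(a,x)^{-1}\omega(ax)\bigr)_{a\in\Lambda}\in Y^\Lambda,
\]
for which the $S_a$ are shifts. It is parallel along $\cR$ exactly when $\omega$
is.

If $\cR$ is admissible and $\omega$ is equivariant, then $\cR[\omega]$ is
$\Lambda$-invariant and admissible. Indeed, choose measurably a base point $o(x)$
in each atom of $\xi_\cR$. Then $\xi_{\cR[\omega]}$ is generated by $\xi_\cR$ and
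the map $x\mapsto\Theta_{x,o(x)}\omega(x)$.

\begin{theorem}\label{symmetry}
Let $T\in\Lambda$, and let a block cocycle have holonomies along $W^s_T$ and
$W^u_T$. Then every equivariant field satisfies
$h(T,W^s_T[\omega])=h(T^{-1},W^u_T[\omega])$.
\end{theorem}

\begin{proof}
\emph{Step 1: a compact extension.}
Let $\delta\in G$ be the central element which multiplies each summand by
$e^\lambda$, where $\lambda$ is the exponent of $T$ there. Put
$B_n(x)=\delta^{-n}A(T^n,x)$ and $\|w\|_*=\max(\|w\|,\|w^{-1}\|)$. Then
$\frac1n\log\|B_n\|_*\to0$ boundedly almost everywhere. Choose a cocompact
lattice $\Gamma<G$ \cite{Bo}. The map $\tilde T(x,z)=(Tx,B_1(x)z)$ preserves the
product of $\mu$ and Haar measure on $M\times G/\Gamma$.

We claim that $h(\tilde T)=h_\mu(T)$. Fix $\e>0$ and a finite partition of
$G/\Gamma$ with piecewise smooth boundaries. For almost every $x$ and large $n$,
the maps $B_j(x)$, $0\le j<n$, are $e^{\e n}$-Lipschitz on $G/\Gamma$. Divide
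$G/\Gamma$ into $O(e^{2\e n\dim G})$ cells of diameter $e^{-2\e n}$. Outside cells
of total volume $O(ne^{-\e n})$, the cell containing $z$ determines its itinerary
of length $n$. So the fiber entropy is at most $2\e\dim G$, and the
Abramov--Rokhlin formula gives the claim.

\emph{Step 2: a discrete cocycle.}
Fix a Borel section $\sigma:G/\Gamma\to G$ with relatively compact image. Define
\[
\tilde\omega(x,z)=\sigma(z)^{-1}\omega(x),\qquad
\rho_n(x,z)=\sigma(B_n(x)z)^{-1}B_n(x)\sigma(z)\in\Gamma .
\]
Then
\begin{equation}\label{twist}
\tilde\omega\circ\tilde T^n=\delta^nS_T^n\,\rho_n\,\tilde\omega .
\end{equation}
By comparison with Haar measure, $\#\{w\in\Gamma:\|w\|_*\le r\}$ grows at most
polynomially in $r$. So $\sum_{w\in\Gamma}\|w\|_*^{-C}<\infty$ for some $C$, and
the Gibbs inequality gives
\begin{equation}\label{small}
H(\rho_n)\le C\int\log\|\rho_n\|_*+O(1)=o(n).
\end{equation}
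Here and below a map is identified with the partition into its level sets.

\emph{Step 3: lifted partitions.}
Let $\xi$ be the partition of (P2) for $W^s_T$, with base points $o=o(x)$, and let
$\zeta=\xi_{W^s_T[\omega]}$. Lift each partition $\eta\ge\xi$ to the partition
$\tilde\eta$ with atoms $\{(y,\Theta_{xy}z):y\in\eta(x)\}$. The lift of $T\eta$ is
$\tilde T\tilde\eta$. The measure preserving map $(x,z)\mapsto(x,\Theta_{xo}z)$
takes $\tilde\eta$ to the product of $\eta$ with the partition into points. Hence
lifting preserves conditional entropies. Put
\[
w(x,z)=\sigma(\Theta_{xo}z)^{-1}\Theta_{xo}\sigma(z)\in\Gamma .
\]
Then $w\tilde\omega=\sigma(\Theta_{xo}z)^{-1}\Theta_{xo}\omega(x)$, and
$\Theta_{xo}z$ is constant on the atoms of $\tilde\xi$. Therefore
\begin{equation}\label{same}
\tilde\xi\vee\tilde\omega\vee w=\tilde\zeta\vee w .
\end{equation}

\emph{Step 4: comparison.}
Fix $n$ and put $R=\tilde T^n$, $\cC=(\rho_n)_R$ and
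$\mathcal A=\cC\vee\tilde\omega$. By \eqref{twist}, $\mathcal A$ is $R$-invariant.
By \eqref{same} and Lemma~\ref{countable}, the two numbers
\[
H(R^m\tilde\xi\mid\tilde\xi\vee\mathcal A)=mH(R\tilde\xi\mid\tilde\xi\vee\mathcal A),
\qquad
H(R^m\tilde\xi\mid\tilde\zeta\vee\cC)=mH(R\tilde\zeta\mid\tilde\zeta\vee\cC)
\]
differ by $o(m)$, so they are equal. By Step 1, Lemma~\ref{relative}(2) applies to
$\tilde\xi$. We get $h(R)-h(R|_{\mathcal A})=H(R\tilde\zeta\mid\tilde\zeta\vee\cC)$.
Lemma~\ref{relative}(1) now yields
\[
nh(T,W^s_T[\omega])-H(\rho_n)\le h(R)-h(R|_{\mathcal A})\le nh(T,W^s_T[\omega]).
\]
Repeat the argument for $T^{-1}$. Since $\rho_{-n}=(\rho_n\circ R^{-1})^{-1}$, the
$\sigma$-algebra $\mathcal A$, the middle term and $H(\rho_n)$ do not change. So
the two entropies in the theorem differ by at most $H(\rho_n)/n$, which tends to
$0$ by \eqref{small}.
\end{proof}

\subsection{Crossing a Lyapunov hyperplane}

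We return to the elements $f,g$ of Section~\ref{sectech}.

\begin{corollary}\label{crossing}
Let a block cocycle have holonomies along $W^s_f$ and $W^u_f$. There is an
equivariant field $\omega$, parallel along $V^-$ and $V^+$, such that:
\begin{enumerate}
\item $h(f,W^s_f[\omega])=h(f^{-1},W^u_f[\omega])$;
\item every field which is parallel along $V^-$ or along $V^+$ is parallel along
both $W^s_f[\omega]$ and $W^u_f[\omega]$;
\item if $h(f^{-1},V^+)=h_\mu(f)$, then $W^s_f[\omega]=W^s_f$ and
$W^u_f[\omega]=W^u_f$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\omega'$ be parallel along $V^-$. Theorem~\ref{symmetry} for $g$ gives
$h(g^{-1},V^+[\bar\omega'])=h_\mu(g)$. By Lemma~\ref{equality}, $\omega'$ is
parallel along $V^+$. The converse is symmetric.

Among equivariant fields parallel along $V^\pm$, choose $\omega$ minimizing
$h(f,W^s_f[\omega])$. The minimum is attained by the product of a minimizing
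sequence. Property (1) is Theorem~\ref{symmetry} for $f$. If $\omega'$ is as in
(2), replacing $\omega$ by $(\omega,\bar\omega')$ cannot lower the left side of
(1), and hence does not lower the right side either. Lemma~\ref{equality} gives
(2). In (3), the inclusion $V^+\subset W^u_f[\omega]$ shows that both sides of (1)
equal $h_\mu(f)$, and Lemma~\ref{equality} applies again.
\end{proof}

\section{Flat bundles and a lower bound for entropy}\label{secflat}

\subsection{The unipotent group of a flat bundle}

Let $\cR\subset W^s_f$ be admissible, $\zeta=\xi_\cR$ and $\zeta_n=f^{-n}\zeta$.
Related points lie in one atom of $\zeta_n$ for all large $n$. Also
$\mu_x^{\zeta_n}\ll\mu_x^{\zeta_{n+1}}$, because $H(\zeta_n\mid\zeta_{n+1})<\infty$.

A \emph{flat bundle} along $\cR$ consists of the following data.
\begin{itemize}
\item A measurable Euclidean bundle $\V$ on which $f^{\pm1}$ act linearly with
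bounded norm. In its Oseledets splitting $\V=\bigoplus_{\beta\ge0}\V_\beta$ the
exponent of $\V_\beta$ is $-\beta$, and $\V_0$ is spanned by an $f$-invariant
nonzero section $\iota$.
\item Measurable linear identifications $\V(x)=\V(y)$ along $\cR$ which are
transitive, commute with $f$, preserve the subspaces $\V_{>\beta}$, and satisfy
$\iota(y)-\iota(x)\in\V_{>0}$.
\end{itemize}
We may assume that the norm $q_x$ on $\V(x)$ makes the splitting orthogonal and
that $q_x(\iota(x))=1$. Then $q_x(\iota(y))\ge1$ along $\cR$. Let $\delta_t$ act
on $\V_\beta(x)$ by $e^{t\beta}$.

For $(x,y)\in\cR$ let $u_{xy}$ be the automorphism of $\V(x)$ which maps each
$\V_\beta(x)$ onto $\V_\beta(y)$ and induces the identity on each
$\V_{\ge\beta}/\V_{>\beta}$. Then $u_{yz}u_{xy}=u_{xz}$ and
$u_{xy}\iota(x)=\iota(y)$. Let $\Sigma_n(x)$ be the support of the image of
$\mu_x^{\zeta_n}$ under $y\mapsto u_{xy}$. Let $U(x)$ be the closed unipotent group
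generated by these increasing sets. Almost every point is mapped into the support,
so $\Sigma_n(x)$ contains the identity. Also $\Sigma_n(x)=\Sigma_n(y)u_{xy}$ for
$y\in\zeta_n(x)$. Hence $u_{xy}\in U(x)=U(y)$ along $\cR$.

The family $U$ is $f$-invariant, and conjugation by $f^n$ moves each element of
$U(x)$ toward the identity. Apply Poincar\'e recurrence to the distance from the
identity to the other components of $U(x)$. It shows that $U(x)$ is connected. Its
Lie algebra is an invariant subbundle of $\operatorname{End}\V$, so it splits along
the Oseledets decomposition. Thus $\delta_t$ normalizes $U(x)$.

The orbit $O(x)=U(x)\iota(x)$ of this connected unipotent group is a closed
semialgebraic submanifold with an invariant Radon measure $\vol$. It is constant
along $\cR$ and $\delta_t$-invariant. Computing the Jacobian at the fixed point
$\iota(x)$ gives
\[
\vol(\delta_tB)=e^{tQ}\vol(B),\qquad
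Q=\sum_\beta\beta\dim\bigl(T_{\iota(x)}O(x)\cap\V_\beta(x)\bigr).
\]
By ergodicity $Q$ is constant.

\subsection{The estimate}

Let $\cL(x)$ be the Polish space of continuous functions on the set of Euclidean
norms on $\V(x)$, modulo constants. The group $GL(\V(x))$ acts on it continuously.

\begin{proposition}\label{lower}
Suppose that every measurable section $\ell_x\in\cL(x)$ which is constant along
$\cR$ is fixed by $u_{xy}$ along $\cR$. Let
$\cR'=\{(x,y)\in\cR:\iota(x)=\iota(y)\}$. Then
$\Delta:=h(f,\cR)-h(f,\cR')\ge Q$.
\end{proposition}

\begin{proof}
The relation $\cR'$ is admissible, as one sees by choosing base points. Let
$\beta_1$ be the least positive $\beta$, and fix $K>Q/\beta_1$.

\emph{Step 1: an averaging inequality.}
Fix $x$, write $q=q_x$, and let $du$ be normalized Haar measure on a compact
neighborhood $\Omega$ of the identity in $U(x)$. We claim that
\begin{equation}\label{average}
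\int_\Omega q(\delta_tuv)^{-K}du\le C(x)\,e^{-tQ}q(v)^{-K}
\qquad(v\in O(x),\ t\ge0).
\end{equation}
If $q(v)$ is large, then
$q(\delta_tuv)\ge e^{t\beta_1}q(uv-\iota(x))\ge\mathrm{const}\cdot e^{t\beta_1}q(v)$,
and \eqref{average} follows. The other $v$ form a compact subset of $O(x)$. For
them the distribution of $uv$ has uniformly bounded density with respect to
$\vol$. The left side is then at most a constant times
\[
\int q(\delta_tv')^{-K}d\vol(v')=e^{-tQ}\int q^{-K}d\vol .
\]
The last integral is finite. Indeed, within $O(x)$ the set $\{q\le e^{t\beta_1}\}$
lies in $\delta_t\{q\le2\}$, so its volume is at most a constant times $e^{tQ}$.

\emph{Step 2: limits of the transverse measures.}
For a Euclidean norm $q'$ on $\V(x)$ put
\[
\ell^n_x(q')=\log\int q'(\iota(y))^{-K}d\mu_x^{\zeta_n}(y).
\]
These functions satisfy
\begin{gather}
q''\le e^sq'\ \Longrightarrow\ \ell(q'')\ge\ell(q')-Ks,\label{lip}\\
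\int_\Omega\ell(q\circ\delta_tu\delta_{-t})\,du
\le\ell(q\circ\delta_{-t})-tQ+\log C(x).\label{jensen}
\end{gather}
The second follows from Jensen's inequality and \eqref{average} with
$v=\delta_{-t}\iota(y)$.

Read in orthonormal frames, the functions $\ell^n_x-\ell_x^n(q_x)$ are locally
bounded and equicontinuous, uniformly in $x$ and $n$, by \eqref{lip}. Take any
subsequence, and apply weak compactness in $L^2(\mu)$ and Mazur's lemma to the
values at a countable dense set of norms. We obtain convex combinations of its
tails which converge locally uniformly for almost every $x$. Any such limit
$\ell_x$ satisfies \eqref{lip} and \eqref{jensen}. Its class in $\cL(x)$ is constant
along $\cR$, since $\ell^n_x=\ell^n_y$ for related points and large $n$.

By hypothesis this class is fixed by $U(x)$. So $\ell_x(q'\circ u)-\ell_x(q')$ is
independent of $q'$ and defines a homomorphism $U(x)\to\R$. It vanishes by
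\eqref{lip}, because powers of a unipotent matrix grow polynomially. Now
\eqref{jensen} becomes
\begin{equation}\label{growth}
\ell_x(q\circ\delta_{-t})-\ell_x(q)\ge tQ-\log C(x).
\end{equation}

\emph{Step 3: decay at small scales.}
For $m\in\Z$ put $q^m_x=q_{f^mx}\circ f^m$. Define
\[
a_n(x)=\ell^0_x(q_x^{-n}),\qquad b_n=\int(a_0-a_n)\,d\mu .
\]
By \eqref{lip}, $|a_{n+1}-a_n|$ is uniformly bounded. Equivariance gives
$\ell_x^n(q_x^m)=a_{n-m}(f^nx)$, so
\[
b_n-b_{n-m}=\int\bigl(\ell^n_x(q^m_x)-\ell^n_x(q_x)\bigr)d\mu .
\]
For fixed $m>0$, apply Step 2 to a subsequence realizing the lower limit of this
expression. We have $q_x^m\le e^{o(m)}q_x\circ\delta_{-m}$ almost everywhere. By
\eqref{lip} and \eqref{growth}, $\ell_x(q_x^m)-\ell_x(q_x)\ge mQ-o(m)$, where the
error depends on $x$ but not on the limit $\ell$. The same difference is at least
$-\mathrm{const}\cdot m$. Dominated convergence gives
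$\liminf_n(b_n-b_{n-m})\ge mQ-o(m)$, and therefore $\liminf b_n/n\ge Q$.

\emph{Step 4: comparison with entropy.}
Let $\zeta'=\xi_{\cR'}$ and $I_n=I(f^n\zeta\mid\zeta)-I(f^n\zeta\mid\zeta')$. By
\eqref{additive}, $I_n/n\to\Delta$ almost everywhere. So for $\e>0$ the measure of
$B_n=\{I_n>n(\Delta+\e)\}$ tends to $0$.

Let $C=(f^n\zeta)(x)$. The function $\varphi(y)=q_x^{-n}(\iota(y))^{-K}\le1$ on
$\zeta(x)$ is constant on the atoms of $\zeta'$. Hence
\begin{align*}
e^{a_n(x)}=\int\varphi\,d\mu_x^\zeta
&\ge\int_C\frac{\varphi(y)}{\mu_y^{\zeta'}(C)}\,d\mu_x^\zeta(y)
=\int\varphi\,e^{-I_n}d\mu_x^{f^n\zeta}\\
&\ge e^{-n(\Delta+\e)}\Bigl(e^{a_0(f^{-n}x)}-\mu_x^{f^n\zeta}(B_n)\Bigr).
\end{align*}
The first term in parentheses is positive, with distribution independent of $n$.
The second tends to $0$ in measure. Thus $a_0-a_n\le n(\Delta+2\e)$ on sets whose
measures tend to $1$. As $(a_0-a_n)/n$ is bounded, $\limsup b_n/n\le\Delta$.
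\end{proof}

\section{Conclusion of the proof of Theorem \ref{tech}}\label{secconcl}

Number the negative exponents of $f$ so that $\lambda_1<\lambda_2<\cdots$. Let
$W^i$ be the strong stable foliation with rate $\lambda_i$, and let $W^0$ be the
partition into points.

\subsection{Holonomies and affine structures}

These constructions are of a familiar kind (compare \cite{V,KRH2}), and we include
the short proofs. Write $w_n\prec e^{\rho n}$ if
$\limsup\frac1n\log\|w_n\|<\rho$.

\begin{lemma}\label{recursion}
Let $B^{(n)}=B_{n-1}\cdots B_0$ be products of linear isomorphisms with
$\|(B^{(n)})^{\pm1}\|=e^{\pm\kappa n+o(n)}$. Suppose that
$\|w_n\|\le e^{\rho n+o(n)}$ and $w_{n+1}-B_nw_n\prec e^{\rho n}$. If
$\kappa\ne\rho$, then $w_n\prec e^{\rho n}$. If $\kappa=\rho$, there is a unique $w$
with $w_n-B^{(n)}w\prec e^{\rho n}$.
\end{lemma}

\begin{proof}
The increments of $z_n=(B^{(n)})^{-1}w_n$ are $\prec e^{(\rho-\kappa)n}$. If
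$\kappa<\rho$, sum them from $0$ to $n$. If $\kappa\ge\rho$, then $z_n$ converges to
some $w$ with error $\prec e^{(\rho-\kappa)n}$. When $\kappa>\rho$, the bound on
$w_n$ gives $w=0$.
\end{proof}

\begin{proposition}\label{affine}
Each $E_i$ has a holonomy $\Theta_{xy}:E_i(x)\to E_i(y)$ along $W^s_f$. If
$\lambda_i<0$, there are measurable vectors $\pi_x(y)\in E_i(x)$, defined along
$W^i$, such that
\[
\pi_x(z)=\pi_x(y)+\Theta_{yx}\pi_y(z),\qquad
\pi_{ax}(ay)=D_xa\,\pi_x(y)\quad(a\in\Lambda),
\]
and $\pi_x(y)=0$ if and only if $y\in W^{i-1}(x)$.
\end{proposition}

\begin{proof}
Let $y\in W^s_f(x)$, $x_n=f^nx$ and $y_n=f^ny$. For large $n$ let $\tau_n$ be
Riemannian parallel transport from $x_n$ to $y_n$, and let
$v_n=\exp_{x_n}^{-1}y_n$. Then
\[
\tau_{n+1}Df=Df\,\tau_n+O(\|v_n\|^\theta),\qquad
v_{n+1}=Df\,v_n+O(\|v_n\|^{1+\theta}).
\]
Apply Lemma~\ref{recursion} to each $w_n=\pr_j\tau_n|_{E_i(x_n)}$, with $\rho=0$ and
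$\kappa=\lambda_j-\lambda_i$. It gives a unique linear map
$\Theta_{xy}:E_i(x)\to E_i(y)$ with
\begin{equation}\label{hol}
\bigl(D_yf^n\,\Theta_{xy}(D_xf^n)^{-1}-\tau_n\bigr)\big|_{E_i(x_n)}\prec1 .
\end{equation}
For $y\in W^i(x)$, apply it to each $w_n=\pr_jv_n$, with $\rho=\lambda_i$ and
$\kappa=\lambda_j$. It gives a unique $\pi_x(y)\in E_i(x)$ with
\begin{equation}\label{pi}
v_n-D_xf^n\pi_x(y)\prec e^{\lambda_in}.
\end{equation}
For three points at mutual distances at most $r$, parallel transports compose and
the vectors $\exp^{-1}$ add up to errors $O(r^2)$. Each $a\in\Lambda$ respects them
up to errors $O(r^\theta)$ and $O(r^{1+\theta})$ respectively. So all the required
identities for $\Theta$ and $\pi$ follow from uniqueness in \eqref{hol} and
\eqref{pi}.

If $y\ne x$, then $\rho=\limsup\frac1n\log\|v_n\|$ is finite, since $f^{-1}$ is
Lipschitz. It is one of the $\lambda_j$, as otherwise Lemma~\ref{recursion} would
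give $v_n\prec e^{\rho n}$. With \eqref{pi} this proves the last assertion.
\end{proof}

\subsection{Entropy of one step of the filtration}

Proposition~\ref{affine}, for $f$ and $f^{-1}$, allows us to apply
Corollary~\ref{crossing} to $\bigoplus E_i$. Let $\omega$ be the resulting field.

\begin{proposition}\label{step}
For each $i\in J^-$ there is an integer $0\le n_i\le m_i$ with
\[
h(f,W^i[\omega])-h(f,W^{i-1}[\omega])=n_i|\lambda_i| .
\]
\end{proposition}

\begin{proof}
Let $\cR=W^i[\omega]$ and $\cR'=W^{i-1}[\omega]$, so that $V^-\subset\cR'$. Put
$\V=\R\oplus E_i$ and $\iota=(1,0)$. Identify $\V(y)$ with $\V(x)$ along $\cR$ by
\[
(r,v)\mapsto(r,\ r\pi_x(y)+\Theta_{yx}v).
\]
This is a flat bundle, and $\iota(x)=\iota(y)$ exactly along $\cR'$. The map $u_{xy}$
is $(r,v)\mapsto(r,v+r\pi_x(y))$. Viewed as a map $\V(x)\to\V(y)$, it is
$1\oplus\Theta_{xy}$. So $U(x)$ is the group of translations by a subspace
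$F(x)\subset E_i(x)$, and $\pi_x(y)\in F(x)=\Theta_{yx}F(y)$ along $\cR$. Put
$n_i=d=\dim F$. Then $Q=d|\lambda_i|$.

\emph{Lower bound.}
Let a section of $\cL$ be constant along $\cR$, and read it in frames as a field.
Since $\pi=0$ along $V^-$, it is parallel along $V^-$. By
Corollary~\ref{crossing}(2) it is parallel along $\cR$, which means that it is fixed
by $u_{xy}$. Proposition~\ref{lower} gives $h(f,\cR)-h(f,\cR')\ge d|\lambda_i|$.

\emph{Upper bound.}
This adapts the corresponding bound in \cite{LY}. Let $\zeta=\xi_\cR$. Choose
measurably a base point $o$ in each atom of $\zeta$ and a basis of $F(o)$. Let
$\psi(x)\in\R^d$ be the coordinates of $\pi_o(x)$. Then $\xi_{\cR'}=\zeta\vee\psi$.
There are measurable isomorphisms $B(x):F(x)\to\R^d$ with
\[
\psi(y)-\psi(x)=B(x)\pi_x(y)\qquad(y\in\zeta(x)).
\]
Fix $\e>0$. Choose a finite partition of $\R^d$ with $\psi_*\mu$-null boundaries whose
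preimage $\cP$ satisfies $H(f\zeta\mid\zeta\vee\cP)<h(f,\cR')+\e$. Let $\cD_n$ be the
preimage under $\psi$ of the grid of side $r_n=e^{-n(|\lambda_i|+\e)}$.

Let $0\le j<n$ and $y\in(\zeta\vee f^{-j}\cD_n)(x)$. Then $f^jy\in\zeta(f^jx)$, so
\[
|\psi(y)-\psi(x)|\le\|B(x)\|\,\|(D_xf^j|_{E_i})^{-1}\|\,\|B(f^jx)^{-1}\|\sqrt d\,r_n .
\]
The right side tends to $0$ in measure as $n\to\infty$, uniformly in $j<n$. Hence
$\max_{j<n}H(\cP\mid\zeta\vee f^{-j}\cD_n)\to0$, and
\[
H(f^n\zeta\mid\zeta\vee\cD_n)=\sum_{j=0}^{n-1}H(f\zeta\mid\zeta\vee f^{-j}\cD_n)
\le n\bigl(h(f,\cR')+\e\bigr)+o(n).
\]
By Lemma~\ref{countable},
\[
nh(f,\cR)-o(n)=H(f^n\zeta\mid\zeta\vee\cD_0)
\le H(f^n\zeta\mid\zeta\vee\cD_n)+H(\cD_n\mid\cD_0).
\]
The last term is at most $nd(|\lambda_i|+\e)+O(1)$. Divide by $n$, and let
$n\to\infty$ and then $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tech}]
Sum Proposition~\ref{step} over $i\in J^-$ and subtract the result from (P3). Since
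$V^-[\omega]=V^-$, we get
\[
\sum_{i\in J^-}(\gamma_i-n_i)|\lambda_i|=h_\mu(f)-h(f,W^s_f[\omega])\ge0 .
\]
The same argument for $f^{-1}$ gives integers $n_i$, $i\in J^+$, with
\[
\sum_{i\in J^+}(\gamma_i-n_i)|\lambda_i|=h_\mu(f)-h(f^{-1},W^u_f[\omega]).
\]
The right sides agree by Corollary~\ref{crossing}(1). This is \eqref{techeq}
evaluated at $f$, which suffices because all the functionals are proportional.

For the last assertion we may name the classes so that $\gamma_j=0$ on $J^+$. By (P3)
and Corollary~\ref{crossing}(3), $\omega$ is parallel along $W^s_f$ and $W^u_f$.
Proposition~\ref{step} and (P3) then give $n_i=\gamma_i$.
\end{proof}

\section{Conditional measures for $C^\infty$ actions}

We prove Theorem~\ref{structure}(2). In this section $\alpha$ is $C^\infty$ and the
spectrum is TNS.

\subsection{Normal forms}

Let $a$ be an ergodic element. Give linear functions on $E_i$ the weight
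$|\chi_i(a)|$. Kalinin and Sadovskaya \cite[Corollary 2.4 and Theorem 2.5]{KS}
construct a measurable family of smooth diffeomorphisms
$\cN^a_x:W^s_a(x)\to T_xW^s_a$, with $\cN^a_x(x)=0$ and derivative the identity at $x$.
In these charts the transition maps within a leaf and the elements of $\Lambda$ are
polynomial maps which preserve the filtration of polynomials by weighted degree. In
particular their degrees are bounded.

Fix a coarse class $c$, and choose $f,g$ as in Section~\ref{sectech} with $J^-=c$ and
$J^+=\emptyset$. Then $W^u_f=V^+$. Let $p_x:W^s_f(x)\to E_c(x)$ be the
$E_c$-component of $\cN^f_x$. The weights in $c$ are the smallest ones, so the
transition maps and the elements of $\Lambda$ descend to polynomial maps in the
coordinates $p_x$.

\begin{lemma}\label{charts}
The following hold on a set of full measure.
\begin{enumerate}
\item $p_x:W^c(x)\to E_c(x)$ is a diffeomorphism.
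\item If $y\in W^s_f(x)$ and $p_x(y)=0$, then $y\in V^-(x)$.
\item If an ergodic element $a$ contracts $W^c$, then
$\Phi_x=\cN^a_x\circ(p_x|_{W^c(x)})^{-1}$ is a polynomial map of degree bounded
independently of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Below, $n$ runs through the return times to a set of positive measure on which the
local leaves and the charts have uniform size and uniformly bounded derivatives up to
the order needed.

(1) At $f^nx$ the map is a diffeomorphism between neighborhoods of uniform size.
Compact subsets of $W^c(x)$ and of $E_c(x)$ are eventually mapped into these
neighborhoods. Equivariance gives the claim.

(2) Suppose that $y\in W^i(x)\setminus W^{i-1}(x)$ with $i\in c$. By \eqref{pi} the
direction of $v_n$ approaches $E_i(f^nx)$. So $p_{f^nx}(f^ny)\ne0$ for large $n$, and
hence $p_x(y)\ne0$.

(3) We have $\Phi_x=P'_n\circ\Phi_{a^nx}\circ P_n$, where the polynomial maps $P_n$ and
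$P'_n$ represent $a^n$ in the charts $p$ and $a^{-n}$ in the charts $\cN^a$. There are
$\e,C>0$, independent of $x$, such that for each $v$ and large $n$ we have
$\|P_n(v)\|\le e^{-\e n}$, and $P'_n$ is $e^{Cn}$-Lipschitz on the unit ball. The second
bound holds because jets of $a^{-n}$ of a fixed order grow at most exponentially.
Replace $\Phi_{a^nx}$ by its Taylor polynomial of a fixed order $N>C/\e$. The error in
$\Phi_x(v)$ tends to $0$, so $\Phi_x$ is a pointwise limit of polynomials of bounded
degree.
\end{proof}

\subsection{Coarse Lyapunov foliations}\label{coarse}

We linearize the normal forms on a space of polynomials, as in \cite{BEFR}, and
identify this space inside a jet bundle, in the spirit of \cite{Me}.

Let $\PP(x)$ be the space of polynomials in $p_x$ of weighted degree at most
$\max_{i\in c}|\lambda_i|$. As a space of functions on $W^s_f(x)$ it depends only on the
leaf. For large $N$ it embeds in the space $\mathcal J(x)$ of $N$-jets at $x$ of functions
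on $W^c(x)$. The bundle $\mathcal J$ is a quotient of the jet bundle of $M$, so each
$a\in\Lambda$ acts on it with bounded norm by $\varphi\mapsto\varphi\circ a^{-1}$.

Filter $\mathcal J$ by the order of vanishing. The graded pieces are the symmetric powers
of $E_c^*$. So a monomial of weight $\beta$ contributes the exponent
$\beta\chi(a)/\chi(f)$ for $a$, where $\chi$ is any exponent in $c$. Counting dimensions,
the invariant subbundle $\PP_{\le\beta}\subset\PP$ of polynomials of weighted degree at
most $\beta$ is the sum of the Oseledets subspaces of $\mathcal J$ with $f$-exponent at
most $\beta$.

It follows that $\V=\PP^*$, with $\iota(y)$ the evaluation at $y$, is a block cocycle and a
flat bundle along $W^s_f$. Here $\V_{>\beta}$ is the annihilator of $\PP_{\le\beta}$. The
maps $u_{xy}:\V(x)\to\V(y)$ form a holonomy along $W^s_f$.

Repeat the construction with $g^{-1}$ in place of $g$, and with an ergodic element $f'$
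near $g^{-1}$ which contracts $W^c$. By the description above it gives the same subbundle
of $\mathcal J$. So $\V$ also has a holonomy along $W^s_{f'}\supset V^+=W^u_f$. By
Corollary~\ref{crossing}(2),(3), every field parallel along $V^-$ is parallel along $W^s_f$.

We claim that $u_{xy}$ is the identity along $V^-$. The element $b=(f')^{-1}$ has stable
foliation $V^-$, and its exponent on $\V_\beta$ is $\kappa\beta$ with $\kappa>0$. Choose base
points $o(x)$ in the atoms of the partition of (P2) for $b$. Let $r(x)$ be the logarithmic
distortion between the norms $q_x$ and $q_{o(x)}$. Then $r(b^nx)/n\to0$ in measure, hence
almost everywhere along a subsequence. For $y\in V^-(x)$, the points $b^nx$ and $b^ny$
eventually have the same base point. So each vector of $\V(x)=\V(y)$ has the same forward
$b$-exponent at $x$ and at $y$. Thus $\V_{\le\beta}(x)=\V_{\le\beta}(y)$. The spaces
$\V_{\ge\beta}$ also agree, and the claim follows. Together with Lemma~\ref{charts}(2) it
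gives
\begin{equation}\label{fibers}
p_x(y)=0\iff y\in V^-(x)\qquad\text{along }W^s_f .
\end{equation}

By the claim, a field which is constant along $W^s_f$ under the identifications is parallel
along $V^-$. It is therefore parallel along $W^s_f$, that is, fixed by $u_{xy}$. Apply this
first to the closed set $\iota(W^s_f(x))\subset\V(x)$, which is a polynomially embedded copy
of $E_c(x)$. We get $O(x)\subset\iota(W^s_f(x))$. By Lemma~\ref{charts}(1),
\[
S_c(x)=W^c(x)\cap\iota^{-1}(O(x))
\]
is a connected smooth submanifold. These submanifolds form an $f$-invariant foliation which
carries the conditional measures on $W^c$. The exponents of $f$ on $TS_c$ add up to $-Q$.
Next apply the same invariance to sections of $\cL$. Proposition~\ref{lower}, \eqref{fibers}
and (P3) give
\[
h(f,S_c)=h(f,W^c)=h(f,W^s_f)-h(f,V^-)\ge Q .
\]
By (P4) the conditional measures are equivalent to volume on $S_c(x)$. This proves the first
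assertion of Theorem~\ref{structure}(2).

\subsection{Stable foliations}

Let $a$ be regular. By (P1) we may perturb $a$ and assume that it is ergodic. In $\R^k$, join
$a$ to $a^{-1}$ by a half circle in a generic plane. It crosses each Lyapunov hyperplane once,
one at a time. Let $c_1,\dots,c_r$ be the classes contracted by $a$, in the order in which their
kernels are crossed. Let $g_1,\dots,g_r$ be the crossing points, and choose $f_j$ near $g_j$ as
above, contracting $W^{c_j}$. Define relations
\[
\cF_0=W^s_a,\qquad\cF_j=\cF_{j-1}\cap W^s_{g_j}.
\]
Comparing signs of exponents and using (P1), we get
$W^{c_j}\subset\cF_{j-1}\subset W^s_{f_j}$ and $\cF_r\subset W^s_a\cap W^u_a$. By \eqref{fibers},
the classes of $\cF_j$ in a class of $\cF_{j-1}$ are the fibers of the map $p$ associated with
$f_j$. So every $\cF_j$ is admissible for $a$. Put $\zeta^j=\xi_{\cF_j}$ and
$d_j=\sum_{i>j}\dim S_{c_i}$.

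Algebraic subsets of $W^s_a(x)$ are defined by the charts $\cN^a$. We use the basic dimension
theory of real algebraic and semialgebraic sets \cite{BCR}, and write $\cH^d$ for Hausdorff measure.

\begin{lemma}\label{induction}
For each $j$ there is an $a$-invariant measurable family of irreducible algebraic sets
$Z_j(x)\ni x$ of dimension $d_j$, constant along $\cF_j$. Moreover,
$\mu_x^{\zeta^j}\ll\cH^{d_j}$.
\end{lemma}

\begin{proof}
We use descending induction on $j$. Stable and unstable leaves meet in isolated points wherever
their tangent spaces intersect trivially. So $\cF_r$ has countable classes, and it is trivial by
Lemma~\ref{equality}. Take $Z_r(x)=\{x\}$.

Assume the lemma for $j$. Fix a typical atom $C$ of $\zeta^{j-1}$, with conditional measure $\nu$.
Write $c=c_j$, and use the charts $p$ and $\cN^a$ at a base point of $C$. By Section~\ref{coarse},
$\Sigma=p(S_c(y))$ is a semialgebraic submanifold of dimension $d_{j-1}-d_j$, the same for almost
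all $y\in C$. For almost every $y$, the atom $C$ contains almost all of a neighborhood of $y$ in
$S_c(y)$. Disintegrating $\nu$ along $S_c$, we see that $p_*\nu$ is absolutely continuous with
respect to volume on $\Sigma$. The conditional measure of $\nu$ on the fiber $p=s$ is absolutely
continuous with respect to $\cH^{d_j}$. It is carried by an algebraic set $Z^s$ of dimension $d_j$.

The map $p$ is Lipschitz on each of countably many sets covering $C$. By the coarea inequality
\cite[2.10.25]{F}, an $\cH^{d_{j-1}}$-null set meets almost every fiber over $\Sigma$ in an
$\cH^{d_j}$-null set. Hence $\nu\ll\cH^{d_{j-1}}$.

By Lemma~\ref{charts}(3), the maps $\sigma_y=(p|_{W^c(y)})^{-1}$ belong to a finite-dimensional space
of polynomial maps. For $B$ in a countable basis of open subsets of $\Sigma$, let $C_B$ be the set of
$y\in C$ such that $p(y)\in B$ and $\sigma_y(s)\in C$ for almost every $s\in B$. These sets cover
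almost all of $C$. Suppose that $\nu(C_B)>0$, and let $Y$ be the smallest algebraic set containing
$\sigma_y$ for almost every $y\in C_B$.

For almost every $y\in C_B$, volume-almost every point of $S_c(y)$ is typical for $\mu$. So
$\sigma_y(s)\in Z^s$ for almost every $s\in B$. By Fubini's theorem and the minimality of $Y$, the set
$Y(s)=\{\sigma(s):\sigma\in Y\}$ lies in $Z^s$ for almost every $s\in B$. Thus the semialgebraic set
$B'=\{s\in\Sigma:\dim Y(s)\le d_j\}$ has full measure in $B$. The union $\bigcup_{s\in B'}Y(s)$ is
semialgebraic of dimension at most $d_{j-1}$. It contains $y=\sigma_y(p(y))$ for almost every
$y\in C_B$.

So $\nu$ is carried by countably many irreducible algebraic sets of dimension $d_{j-1}$. Two distinct
such sets meet in smaller dimension, hence in a $\nu$-null set. Therefore almost every $x$ lies in a
unique one of positive conditional measure, which we call $Z_{j-1}(x)$. By uniqueness this family is
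measurable and $a$-invariant. Apply Lemma~\ref{equality} to the subrelation of $\cF_{j-1}$ defined by
$Z_{j-1}(x)=Z_{j-1}(y)$. It shows that the family is constant along $\cF_{j-1}$.
\end{proof}

Put $Z=Z_0$. The singular set of $Z(x)$ has smaller dimension, so $x$ is almost surely a nonsingular
point. The singular set and the connected components of $Z(x)$ not containing $x$ form a closed subset
of $W^s_a(x)$ which misses $x$. This family of subsets is $a$-invariant. If such a subset were nonempty,
the distance from its image to $a^nx$ would tend to $0$, contrary to Poincar\'e recurrence. So $Z(x)$ is
a connected smooth submanifold.

By Lemma~\ref{induction} and (P4), the conditional measures on $W^s_a$ are equivalent to volume on
$Z(x)$. The closed set $Z(x)$ contains almost all of each $S_{c_j}(x)$, and hence all of it. Since
$\dim Z=\sum_j\dim S_{c_j}$, we get $T_xZ=\bigoplus_jT_xS_{c_j}$. This completes the proof of
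Theorem~\ref{structure}. \qed

\section{Concluding remarks and open problems}

\subsection{The balanced part of the entropy}

The common value in \eqref{techeq} can be positive. For example, let the two generators of $\Z^2$ act on
the two factors of $\T^2\times\T^2$ by hyperbolic automorphisms. Take a product of Markov measures of
positive, non-maximal entropy. Then $0<\gamma_i<1$ for all $i$. In this example the balanced entropy comes
from rank one factors. The proof above attributes it only to the field $\omega$.

\begin{problem}
Suppose that the entropy lost by conditioning on the field $\omega$ of Section~\ref{secconcl} is positive.
Does some measurable time change of the action have a rank one factor of positive entropy?
\end{problem}

\subsection{Regularity and arithmeticity}

The Main Theorem and Theorem~\ref{tech} hold in the $C^{1+\theta}$ class, but our proof of
Theorem~\ref{structure}(2) needs polynomial normal forms. So the conjecture of \cite{KRH} is not settled
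here in its original regularity.

\begin{problem}
Does Theorem~\ref{structure}(2) hold for $C^{1+\theta}$ actions, with $C^1$ submanifolds?
\end{problem}

In the maximal rank case, Katok and Rodriguez Hertz \cite{KRH2} went from absolute continuity to an
arithmetic model for the action.

\begin{problem}
Is every $\Z^k$ action as in part (1) of the Main Theorem measurably isomorphic, up to finite index and
finite quotients, to an affine action on a nilmanifold?
\end{problem}

\begin{thebibliography}{BEFR}
\small

\bibitem[AV]{AV} A. Avila, M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and
applications}, Invent. Math. 181 (2010).

\bibitem[BPS]{BPS} L. Barreira, Ya. Pesin, J. Schmeling, \emph{Dimension and product structure of
hyperbolic measures}, Ann. of Math. 149 (1999).

\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

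\bibitem[Bo]{Bo} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963).

\bibitem[BEFR]{BEFR} A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, \emph{Measure rigidity for
generalized u-Gibbs states and stationary measures via the factorization method}, preprint, 2025.

\bibitem[BRW]{BRW} A. Brown, F. Rodriguez Hertz, Z. Wang, \emph{Smooth ergodic theory of
$\Z^d$-actions}, J. Mod. Dyn. 19 (2023); arXiv:1610.09997.

\bibitem[EL]{EL} M. Einsiedler, E. Lindenstrauss, \emph{Symmetry of entropy in higher rank
diagonalizable actions and measure classification}, J. Mod. Dyn. 13 (2018); arXiv:1803.07762.

\bibitem[F]{F} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[KKRH]{KKRH} B. Kalinin, A. Katok, F. Rodriguez Hertz, \emph{Nonuniform measure rigidity},
Ann. of Math. 174 (2011), 361--400. Numbering follows the arXiv version of March 2008.

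\bibitem[KS]{KS} B. Kalinin, V. Sadovskaya, \emph{Normal forms for non-uniform contractions},
J. Mod. Dyn. 11 (2017); arXiv:1604.03963.

\bibitem[KRH1]{KRH} A. Katok, F. Rodriguez Hertz, \emph{Measure and cocycle rigidity for certain
non-uniformly hyperbolic actions of higher rank abelian groups}, J. Mod. Dyn. 4 (2010); arXiv:1001.2473.

\bibitem[KRH2]{KRH2} A. Katok, F. Rodriguez Hertz, \emph{Arithmeticity and topology of smooth actions of
higher rank abelian groups}, J. Mod. Dyn. 10 (2016); arXiv:1305.7262.

\bibitem[KSp]{KSp} A. Katok, R. Spatzier, \emph{Invariant measures for higher-rank hyperbolic abelian
actions}, Ergodic Theory Dynam. Systems 16 (1996); corrections, 18 (1998).

\bibitem[L1]{L84} F. Ledrappier, \emph{Propri\'et\'es ergodiques des mesures de Sina\"\i},
Publ. Math. IH\'ES 59 (1984).

\bibitem[L2]{L86} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices},
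Lecture Notes in Math. 1186, Springer, 1986.

\bibitem[LS]{LS} F. Ledrappier, J.-M. Strelcyn, \emph{A proof of the estimation from below in Pesin's
entropy formula}, Ergodic Theory Dynam. Systems 2 (1982).

\bibitem[LX]{LX} F. Ledrappier, J.-S. Xie, \emph{Vanishing transverse entropy in smooth ergodic theory},
Ergodic Theory Dynam. Systems 31 (2011).

\bibitem[LY]{LY} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms I, II},
Ann. of Math. 122 (1985).

\bibitem[Me]{Me} K. Melnick, \emph{Non-stationary smooth geometric structures for contracting measurable
cocycles}, Ergodic Theory Dynam. Systems 39 (2019).

\bibitem[PS]{PS} C. Pugh, M. Shub, \emph{Ergodic elements of ergodic actions}, Compositio Math. 23 (1971).

\bibitem[V]{V} M. Viana, \emph{Almost all cocycles over any hyperbolic system have nonvanishing Lyapunov
exponents}, Ann. of Math. 167 (2008).

\end{thebibliography}

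\end{document}
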